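\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dott}{\,\cdot\,}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
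\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Reflectionless solutions of the CH equation]{Real-Valued
Reflectionless Solutions of the Camassa--Holm Equation and Their
Isospectral Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the isospectral sets of real-valued, bounded, reflectionless
solutions of the Camassa--Holm (CH) equation for spectra with finitely or
infinitely many gaps, without smoothness or sign conditions on the
momentum. Under a thickness condition which admits all homogeneous sets as
well as bands of length $e^{-o(|\lambda|)}$, the isospectral set is a torus
on which translations and the conservative CH flow act linearly. In
particular, every periodic conservative solution with $H^1$ initial data is
almost periodic in time, whether or not it breaks.
\end{abstract}
\maketitle

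\section{Introduction}\label{s1}

We consider the Camassa--Holm equation \cite{CH93} in the scaling
\begin{equation}
4u_t-u_{xxt}-2uu_{xxx}-4u_xu_{xx}+24uu_x=0,\quad (x,t)\in\bbR^2. \label{1.1}
\end{equation}
Its conservative solutions are associated with the spectral problem
\cite{EK14}
\begin{equation}
-\psi_{xx}+\psi=\lambda(4u-u_{xx})\psi+\lambda^2w\psi,\quad \lambda=-1/z,
\label{1.2}
\end{equation}
where the measure $w\ge0$ accounts for energy concentrated by wave breaking,
or for the second component of the two-component CH system. In the variable
$z$ the spectrum, with the point $0$ adjoined, is a compact set $\Sigma$.

Gesztesy and Holden \cite{GH} proved that if $\Sigma$ consists of $n+1$
intervals and $0$ is an outer endpoint, then the associated smooth
algebro-geometric solutions, for which $4u-u_{xx}$ has a fixed sign, form a
torus $\bbT^n$. If $0$ is an inner endpoint they found cusped solutions,
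parametrized by $\bbT^{n-1}\times\bbR$. Finite-dimensional tori were later
obtained for the two-component hierarchy \cite{EGHKT}, where $0$ is interior
to a band, and for periodic multi-peakons \cite{EK20}, where $0$ is
isolated. Theta function formulas can be found in \cite{AF01}, \cite{KK}.
The results known to us with infinitely many gaps require a regular
momentum of one sign: see \cite{CM99} for periodic data and \cite{JZ14} for
limits of algebro-geometric data. For general periodic data, direct spectral
theory was developed in \cite{EKN}, but we are not aware of a description of
the isospectral sets or of a proof of almost periodicity in time.

Our principal result, Theorem \ref{t5.7}, concerns every compact set
$\Sigma\ni0$ which near a point $z\neq0$ is homogeneous on scales below
$e^{-o(1/|z|)}$ (Hypothesis \ref{h5.1}). It states that the reflectionless
data with spectrum $\Sigma$ form a compact torus with one circle for each
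gap, and that the flows in $x$ and $t$ are linear on it. The position of $0$
in $\Sigma$ is arbitrary, and $\Sigma$ may be a Cantor set. All periodic data
of locally finite energy are included (Corollary \ref{c5.8}). The
corresponding theories for Jacobi matrices \cite{SY97} and canonical systems
\cite{BLY} assume a Dirichlet regular Widom set with the Direct Cauchy
Theorem, and almost periodicity of Jacobi matrices can fail without the
latter \cite{VY14}. Our sets need not even be Dirichlet regular.

The proof has two main ingredients. The first attaches a bounded two-sided
Jacobi matrix to each fluid particle, in such a way that the CH flow along
characteristics becomes the Toda flow. Connections between peakons, Jacobi
matrices, and Toda flows appear earlier in \cite{BSS01}, \cite{Li},
\cite{CEK}. The Hamiltonian form of \eqref{1.2} is adapted from
\cite{EGHKT}, and conservative solutions decaying at one end were constructed
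by inverse spectral theory in \cite{EK23}. The second ingredient is a
weighted $L^1$ estimate on the gaps, which rests on the fact that the
abelian differentials of the CH equation carry an additional factor $z$. The
parametrization by divisors follows \cite{Cr89}, \cite{SY97}. Abel maps of
infinite genus go back to \cite{MT76}, and we obtain ours by finite-gap
approximation, as is done for Schr\"odinger operators in \cite{SY95}.

Section \ref{s2} recalls conservative solutions, and Section \ref{s3}
collects the spectral theory we use. The correspondence with Jacobi matrices
is established in Section \ref{s4}. Section \ref{s5} is devoted to the
isospectral torus.

\section{The conservative CH system and Lagrangian coordinates}\label{s2}

The notions in this section are those of \cite{BC07}, \cite{HR08},
\cite{GHR13}, except that we assume neither decay nor periodicity.

\begin{hypothesis}\label{h2.1}
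Suppose that $u\in H^1_{\rm loc}(\bbR)\cap L^\infty(\bbR)$ is real-valued and
that $\nu$ is a Borel measure with $w=\nu-u_x^2\,dx\ge0$ and
$\sup_{x\in\bbR}\nu([x,x+1])<\infty$.
\end{hypothesis}

Such pairs $(u,\nu)$ are called \emph{admissible}. They carry the topology of
locally uniform convergence of $u$ and vague convergence of $\nu$. The
conservative CH system is
\begin{equation}
u_t+(u^2+P)_x=0,\quad \nu_t+(2u\nu)_x=8(2u^2-P)u_x,\quad
4P-P_{xx}=8u^2+\nu, \label{2.1}
\end{equation}
with $P$ bounded. If $w=0$, the first equation is the weak form of
\eqref{1.1}.

A \emph{triple} $(y,U,h)$ consists of real-valued functions
$y,U\in AC_{\rm loc}(\bbR)$ and $h\in L^1_{\rm loc}(\bbR)$ of a variable $\xi$
such that $y(\xi)\to\pm\infty$ as $\xi\to\pm\infty$ and
\begin{equation}
\Gamma=\begin{pmatrix}y'&U'\\U'&h\end{pmatrix}\ge0,\quad \Gamma\neq0
\quad\text{a.e.} \label{2.2}
\end{equation}
Here and below a prime denotes $\partial_\xi$ and a dot denotes $\partial_t$.
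A triple \emph{represents} the pair defined by $u\circ y=U$ and
$\nu=y_\#(h\,d\xi)$. By \eqref{2.2} and the Cauchy--Schwarz inequality,
$u\in H^1_{\rm loc}(\bbR)$ and $\nu\ge u_x^2\,dx$. We call a triple
\emph{bounded} if its pair is admissible, and \emph{normalized} if $y'+h=1$
and $y(0)=0$. Every triple can be normalized by a change of the variable
$\xi$. Every admissible pair is represented by a normalized triple, in which
$y$ is the generalized inverse of a distribution function of $dx+\nu$. This
triple is unique up to the choice of the origin in the interval
$y^{-1}(\{0\})$, whose length is $\nu(\{0\})$.

For a bounded triple, let $(\Pi,Q)$ be the unique bounded solution of
\begin{equation}
\Pi'=Qy',\quad Q'=(4\Pi-8U^2)y'-h, \label{2.3}
\end{equation}
so that $\Pi=P\circ y$. A \emph{conservative solution} is a family of pairs
represented by bounded triples which satisfy
\begin{equation}
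\dot y=2U,\quad \dot U=-Q,\quad \dot h=8(2U^2-\Pi)U'. \label{2.4}
\end{equation}
Differentiating $\int\phi(y)Uy'\,d\xi$ and $\int\phi(y)h\,d\xi$ with respect
to $t$, for $\phi\in C_0^\infty(\bbR)$, gives \eqref{2.1} in the sense of
distributions. For periodic data, \eqref{2.4} is, up to scaling and the
choice of the energy variable, the system whose unique solution defines the
conservative flow in \cite{HR08}, \cite{GHR13}.

\section{Basic facts on Hamiltonian systems and Jacobi matrices}\label{s3}

We begin with Hamiltonian systems, for which we refer to \cite{dB68} and
\cite[Chs.\ 3--5]{Re18}. Let $K\ge0$ be a real, locally integrable $2\times2$
matrix function on $[\xi_0,\infty)$ with $K\ne0$ a.e.\ and
$\int\operatorname{tr}K=\infty$, and consider
\begin{equation}
\psi_1'=\lambda(K_{12}\psi_1+K_{22}\psi_2),\quad
\psi_2'=-\lambda(K_{11}\psi_1+K_{12}\psi_2). \label{3.1}
\end{equation}
For $\lambda\in\bbC_+$ there is, up to a factor, exactly one solution
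$\Psi=(\psi_1,\psi_2)^\top$ with $\int\Psi^*K\Psi<\infty$, and it satisfies
\begin{equation}
\Im\big(\overline{\psi_1}\psi_2\big)(\xi)=\Im(\lambda)\int_\xi^\infty\Psi^*K\Psi.
\label{3.2}
\end{equation}
The Weyl function $m(\lambda,\xi)=\psi_2/\psi_1$ is the only solution of
\begin{equation}
m'=-\lambda(K_{11}+2K_{12}m+K_{22}m^2) \label{3.3}
\end{equation}
which remains in $\overline{\bbC_+}\cup\{\infty\}$ for all $\xi\geq\xi_0$. By
de Branges' theorem, $K\mapsto m(\dott,\xi_0)$ is a bijection from such $K$,
modulo changes of the variable $\xi$, onto the analytic maps
$\bbC_+\to\overline{\bbC_+}\cup\{\infty\}$. The transfer matrices of
\eqref{3.1} have determinant one and equal the identity at $\lambda=0$. Their
entries are real entire functions of Cartwright class, and hence
\cite[Lecture 16]{Le96} are bounded by
\begin{equation}
\exp\big(C|\Im\lambda|+o(|\lambda|)\big),\quad |\lambda|\to\infty. \label{3.4}
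\end{equation}

We also need the following result of Poltoratski and Remling.

\begin{theorem}[{\cite[Theorem 1.1]{PR09}}]\label{t3.1}
If a Herglotz function has purely imaginary boundary values a.e.\ on a Borel
set $E$, then the singular part of its measure is carried by the set of all
$s\in\bbR$ with $\lim_{d\downarrow0}|E\cap(s-d,s+d)|/d=0$.
\end{theorem}

Next we turn to Jacobi matrices (cf.\ \cite{Te00}). \emph{Jacobi data}
$X=(U,n_+,n_-)$ consist of a real number $U$ and two functions
\[
n_\pm(z)=\int\frac{d\rho_\pm(s)}{s-z},
\]
where $\rho_\pm\ge0$ are finite, compactly supported measures, possibly zero.
We write $A_\pm=\rho_\pm(\bbR)$. Such data correspond bijectively to bounded
Jacobi matrices $Je_n=a_{n-1}e_{n-1}+b_ne_n+a_ne_{n+1}$, with positive
off-diagonal entries, on finite or infinite intervals of $\bbZ$ containing
$0$. Here $b_0=-2U$, $a_0^2=A_+$, $a_{-1}^2=A_-$, and $\rho_\pm/A_\pm$ is the
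spectral measure of $e_{\pm1}$ for the restriction $J_\pm$ of $J$ to
$\pm n\ge1$. Coefficients beyond the ends of the interval are set to zero.
We introduce
\begin{equation}
\begin{gathered}
D=z+2U+n_++n_-,\quad B=n_+-n_-,\\
F=1/D,\quad G=B/D,\quad H=(D^2-B^2)/D,
\end{gathered}\label{3.5}
\end{equation}
so that $G^2+FH=1$. The matrix elements of $(J-z)^{-1}$ with respect to the
cyclic pair $e_0$, $a_0e_1$ are
\begin{equation}
-F,\quad \tfrac12\big(1+G-(z+2U)F\big),\quad
\tfrac14\big(H+2(z+2U)G-(z+2U)^2F\big). \label{3.6}
\end{equation}
Thus $\bbC\setminus\spec(J)$ is the largest open set to which $F$, $G$, and
$H$ all extend analytically from $\bbC\setminus\bbR$.

\begin{definition}
The \emph{spectrum} of $X$ is the set $\spec(J)\cup\{0\}$. We call $X$
\emph{reflectionless} if $F$, $G$, $H$ have purely imaginary boundary values
a.e.\ on this set, or equivalently, if $\Re D=\Im B=0$ a.e.\ there.
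\end{definition}

Let $\cX_R$ be the set of Jacobi data with $\|J\|\le R$, with the topology of
convergence of $U$ and weak convergence of $\rho_\pm$. On $\cX_R$ one has
\begin{equation}
\operatorname{supp}\rho_\pm\subseteq[-R,R],\quad
4U^2+A_++A_-=\|Je_0\|^2\le R^2. \label{3.7}
\end{equation}
Suppose that $X_N\to X$ and that the spectra of $X_N$ eventually lie in each
neighborhood of a compact set $\Sigma$. By \eqref{3.6} and Vitali's theorem,
$F_N,G_N,H_N$ then converge locally uniformly on $\bbC\setminus\Sigma$, and
the spectrum of $X$ is contained in $\Sigma$. In particular, $\cX_R$ is
compact.

The Toda equations $\dot a_n=a_n(b_{n+1}-b_n)$,
$\dot b_n=2(a_n^2-a_{n-1}^2)$ take the form $\dot J=[L,J]$ with
$Le_n=a_{n-1}e_{n-1}-a_ne_{n+1}$. For bounded initial data they have a unique
global bounded solution, and $J(t)$ is unitarily equivalent to $J(0)$
\cite[Ch.\ 12]{Te00}. Restriction to $n\ge1$ gives
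$\dot J_+=[L_+,J_+]-2a_0^2\langle e_1,\dott\rangle e_1$, where
$L_+e_1=(b_1-J_+)e_1$, and similarly for $J_-$. Differentiating the resolvents
of $J_\pm$ therefore yields
\begin{equation}
\dot U=A_--A_+,\quad \dot n_\pm=\pm2\big[(z+2U)n_\pm+A_\pm+n_\pm^2\big].
\label{3.8}
\end{equation}
With $\Xi=2A_++2A_--(z+2U)^2$ this implies $\dot D=2BD$ and
$\dot B=D^2+B^2+\Xi$, hence
\begin{equation}
\dot F=-2G,\quad \dot G=H+\Xi F,\quad \dot H=-2\Xi G. \label{3.9}
\end{equation}

\section{The spectral transform and the CH flow}\label{s4}

Given a triple, we define a symmetric matrix $K$ by
\begin{equation}
K_{11}=\tfrac12e^{-2y}(h+4UU'+4U^2y'),\quad K_{12}=U'+2Uy',\quad
K_{22}=2e^{2y}y'. \label{4.1}
\end{equation}
It is congruent to $\Gamma$, and $\int^\infty K_{22}=\infty$. We set
$n_+(z,\xi)=e^{2y(\xi)}m(-1/z,\xi)$, and let $n_-(z,-\xi)$ be the same
function formed with the reflected triple $(-y(-\xi),U(-\xi),h(-\xi))$. By
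\eqref{3.3}, for $z\in\bbC_+$ the functions $n_\pm$ are the only solutions of
\begin{equation}
\pm n_\pm'=2y'n_\pm+\frac1{2z}\big[h\pm4U'(U+n_\pm)+4y'(U+n_\pm)^2\big]
\label{4.2}
\end{equation}
which remain in $\overline{\bbC_+}\cup\{\infty\}$. In particular, they are
unaffected by reparametrization and by adding a constant to $y$. In terms of
the Weyl solutions $\psi_\pm$ of \eqref{1.2} one has
$z+2U+2n_\pm=\pm(\psi_{\pm,x}-\lambda u_x\psi_\pm)/(\lambda\psi_\pm)$, so that
our notions of spectrum and of reflectionless data are the usual ones for
\eqref{1.2}. We abbreviate $X(\xi)=(U(\xi),n_+(\dott,\xi),n_-(\dott,\xi))$.

\begin{theorem}\label{t4.1}
$(i)$ A triple is bounded if and only if $X(\xi)$ are Jacobi data for one, and
then for every, $\xi\in\bbR$. The spectrum of $X(\xi)$ and the reflectionless
property do not depend on $\xi$.\\
$(ii)$ The map $(y,U,h)\mapsto X(0)$ is a bijection from the bounded
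normalized triples onto the set of all Jacobi data. If $X_N(0)\to X(0)$ in
$\cX_R$, then $(y_N,U_N)\to(y,U)$ locally uniformly, $X_N(\xi)\to X(\xi)$ for
every $\xi$, and $(u_N,\nu_N)\to(u,\nu)$.\\
$(iii)$ Two sets of Jacobi data belong to the same pair $(u,\nu)$ if and only
if one arises from the other by moving point mass at $s=0$ between $\rho_+$
and $\rho_-$.
\end{theorem}

\begin{proof}
$(i)$ A Herglotz function is the Cauchy transform of a compactly supported
finite measure precisely if it is analytic near $\infty$, real on the real
axis there, and zero at $\infty$. Since transfer matrices are real entire and
equal the identity at $\lambda=0$, this property of $n_\pm$ propagates from
one $\xi$ to all. Suppose that it holds. With $\Theta=h-z(z+4U)y'$, equation
\eqref{4.2} gives
\begin{equation}
zD'=2(U'+y'B)D,\quad zB'=\Theta+2U'B+y'(D^2+B^2), \label{4.3}
\end{equation}
and hence
\begin{equation}
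zF'=-2U'F-2y'G,\quad zG'=\Theta F+y'H,\quad zH'=2U'H-2\Theta G. \label{4.4}
\end{equation}
This system is linear, with coefficients analytic in $z\ne0$ and real for
real $z$. Therefore the spectrum and the reflectionless property are
independent of $\xi$, and all $X(\xi)$ lie in one set $\cX_R$. The terms of
order $1/z$ in \eqref{4.2} read
\begin{equation}
\pm A_\pm'=2y'A_\pm-\tfrac12(h\pm4UU'+4U^2y'). \label{4.5}
\end{equation}
Consequently,
\begin{equation}
(A_--A_+)'=h+qy',\quad q=4U^2-2A_+-2A_-. \label{4.6}
\end{equation}
By \eqref{3.7} we obtain
\begin{equation}
|u|\le R/2,\quad \nu([x,x+1])\le4R^2, \label{4.7}
\end{equation}
so the triple is bounded.

Conversely, let the triple be bounded. Then $U$ and
$\int_\xi^\infty e^{2y(\xi)-2y}(h+y')$ are bounded in $\xi$, and
$2|U'|\le h+y'$. For large $|z|$ the equation
\[
n(\xi)=-\frac1{2z}\int_\xi^\infty e^{2y(\xi)-2y}
\big[h+4U'(U+n)+4y'(U+n)^2\big]
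\]
thus has a unique solution in the unit ball of $C_b(\bbR)$, by the contraction
principle. It solves \eqref{4.2}, is analytic in $z$, is real for real $z$,
and vanishes at $z=\infty$. The corresponding solution of \eqref{3.1} is
\begin{equation}
\psi_1=\exp\Big(\lambda\int_0^\xi\big(U'+2(U+n)y'\big)\Big),\quad
\psi_2=e^{-2y}n\psi_1. \label{4.8}
\end{equation}
For small $|\lambda|$ one has $\psi_1=O(e^{y/2})$ as $\xi\to\infty$. Hence
$\Psi^*K\Psi=O(e^{-y}(h+y'))$ is integrable, and $n=n_+$. The function $n_-$ is
treated by reflection.

$(ii)$ By de Branges' theorem, $n_+(\dott,0)$ determines $K$ on $[0,\infty)$ up
to reparametrization. From $K$, $y(0)=0$, and $U(0)$ one recovers $y$, $U$,
and $h$ successively by \eqref{4.1}. The same applies on $(-\infty,0]$, which
proves injectivity.

Given arbitrary Jacobi data, let $K$ be a Hamiltonian on $[0,\infty)$ with
Weyl function $n_+(-1/\lambda)$. Take $\lambda=i\varepsilon$, $\psi_1(0)=1$ in
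\eqref{3.2} and let $\varepsilon\downarrow0$. Then $\Psi\to(1,0)^\top$ locally
uniformly, and Fatou's lemma gives $\int_0^\infty K_{11}\le A_+$. Hence
$\int_0^\infty K_{22}=\infty$. Thus the functions $y,U,h$ defined by \eqref{4.1}
satisfy \eqref{2.2}, and $e^{2y}=1+\int_0^\xi K_{22}\to\infty$. Repeating this
with $n_-$ and normalizing, we obtain a triple with the prescribed $X(0)$. It
is bounded by $(i)$.

Now let $X_N(0)\to X(0)$ in $\cX_R$. The functions $y_N$, $U_N$, and, for
$z\in\bbC_+$, $n_{\pm,N}(z,\dott)$ are uniformly Lipschitz by \eqref{3.7} and
\eqref{4.2}. Along a subsequence they converge locally uniformly, and
$\Gamma_N$ converges weak$^*$ in $L^\infty$. By \eqref{4.7} the limit is a
bounded normalized triple. Equation \eqref{4.2} is linear in $\Gamma$ and
passes to the limit. The limits of $n_{\pm,N}$ remain in $\overline{\bbC_+}$,
so they are the functions $n_\pm$ of the limiting triple. By injectivity this
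is the triple of $X(0)$, and so the whole sequence converges. Convergence of
the pairs follows from $u\circ y=U$ and
$\int\phi\,d\nu=\int\phi(y)\,d\xi-\int\phi\,dx$.

$(iii)$ On $y^{-1}(\{0\})$ one has $y'=U'=0$, $h=1$, and hence
$\pm n_\pm'=1/(2z)$. Moving the origin within this interval therefore
transfers point mass at $0$ between $\rho_+$ and $\rho_-$. Conversely, let
$X^0$ arise from $X$ by deleting the masses $\rho_\pm(\{0\})$, and let
$(u^0,\nu^0)$ be its pair. Insert intervals with $y'=U'=0$, $h=1$ of lengths
$2\rho_+(\{0\})$ and $2\rho_-(\{0\})$ to the right and left of the origin into
the triple of $X^0$. The resulting triple has the data $X$. Its pair is
$(u^0,\nu^0+2(\rho_++\rho_-)(\{0\})\delta_0)$, which depends only on the sum
of the two masses.
\end{proof}

We may thus speak of the spectrum of an admissible pair, and of reflectionless
pairs. Next we show that each fluid particle evolves by the Toda flow.

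\begin{theorem}\label{t4.2}
Assume Hypothesis \ref{h2.1} and let $(y,U,h)$ be a normalized triple
representing $(u,\nu)$. Let $X(\xi,t)$, with first component $U(\xi,t)$, be the
Toda evolution of $X(\xi)$, and set
$y(\xi,t)=y(\xi)+2\int_0^tU(\xi,t')\,dt'$. Then there is a function $h(\xi,t)$
such that $(y,U,h)(\dott,t)$ is a bounded triple with Jacobi data $X(\xi,t)$
for every $t\in\bbR$, and \eqref{2.4} holds. This global conservative solution
preserves the spectrum and the reflectionless property. If $w=0$ initially,
then $w=0$ for a.e.\ $t$, and $u$ is a weak solution of \eqref{1.1}.
\end{theorem}

\begin{proof}
Let $X(0)\in\cX_R$. Denote by $\cB$ the Banach algebra of bounded analytic
functions on $\{|z|>R+1\}$ which are real on the real axis and vanish at
$\infty$. Then $\cX_R$ embeds continuously in $\bbR\times\cB^2$. Since
$A_\pm=-\lim_{z\to\infty}zn_\pm$, the right-hand side of \eqref{3.8} is a
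polynomial vector field on this space, and its flow is smooth. Hence
$X(\xi,t)$ is locally Lipschitz, and for a.e.\ $\xi$ the derivative
$X'(\xi,t)$ exists for all $t$ and solves the linearization of \eqref{3.8}.

For $\Gamma=\big(\begin{smallmatrix}\alpha&\beta\\\beta&\gamma
\end{smallmatrix}\big)$, let $W_\Gamma(X)$ be the value of $(U',n_+',n_-')$
prescribed by \eqref{4.2} when $(y',U',h)=(\alpha,\beta,\gamma)$. Fix $\xi$,
and let $\Gamma(t)$ be the solution of
\begin{equation}
\dot\alpha=2\beta,\quad \dot\beta=\gamma+q\alpha,\quad \dot\gamma=2q\beta
\label{4.9}
\end{equation}
with initial value \eqref{2.2}, where $q$ is given by \eqref{4.6}. We claim
that $W=W_{\Gamma(t)}(X(\xi,t))$ solves the linearization of \eqref{3.8}.
Write $\partial_W$ for the derivative in the direction $W$. As in \eqref{4.5},
\[
\partial_W(A_--A_+)=\gamma+q\alpha=\dot\beta,\quad
\partial_Wq=16U\beta+4\alpha\dot U.
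\]
The first identity is the linearized equation for $U$. Put $v=U+n_+$ and
$Z=\gamma+4\beta v+4\alpha v^2$. Then
\begin{gather*}
\dot v=2v^2+2z(v-U)-q/2,\quad \partial_Wv=\beta+2\alpha(v-U)+Z/(2z),\\
\dot Z=4vZ+8z(v-U)(\beta+2\alpha v).
\end{gather*}
The linearized equation for $v$ is
$\partial_t(\partial_Wv)=(4v+2z)\partial_Wv-2z\beta-\partial_Wq/2$, and both
sides equal
\[
\gamma+4\alpha v^2+(8\beta+4\alpha z+8\alpha v)(v-U)-2\alpha\dot U+2vZ/z.
\]
The equation for $U+n_-$ follows from the symmetry $t\to-t$, $\xi\to-\xi$,
$\beta\to-\beta$, $n_+\leftrightarrow n_-$. This proves the claim, and by
uniqueness $X'(\xi,t)=W$.

It follows that $U'=\beta$ and $y'=\alpha$, and we define $h=\gamma$. Equation
\eqref{4.9} states that $\dot\Gamma=S\Gamma+\Gamma S^\top$ with
$S=\big(\begin{smallmatrix}0&1\\q&0\end{smallmatrix}\big)$, so $\Gamma(t)$ is
congruent to $\Gamma(0)$. Since also $|y(\xi,t)-y(\xi)|\le R|t|$, we have a
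triple for each $t$. The functions $n_\pm(z,\dott,t)$ solve \eqref{4.2} and
remain in $\overline{\bbC_+}$. Hence they are the functions $n_\pm$ of this
triple, which is bounded by Theorem \ref{t4.1}\,$(i)$. By \eqref{4.5}, the
bounded solution of \eqref{2.3} is $\Pi=U^2+(A_++A_-)/2$, $Q=A_+-A_-$. Thus
$q=8U^2-4\Pi$, and \eqref{2.4} follows from \eqref{3.8} and \eqref{4.9}. The
invariance statements follow from \eqref{3.9}.

If $w=0$ initially, then $\Gamma$ has rank one for a.e.\ $\xi$ and all $t$.
Hence $y'=f^2$, where $f$ is a nontrivial solution of $\ddot f=qf$ and so has
isolated zeros in $t$. By Fubini's theorem, for a.e.\ $t$ one has $y'>0$ and
$h=U'^2/y'$ a.e., that is, $\nu=u_x^2\,dx$.
\end{proof}

Since it is defined particle by particle, this solution does not depend on the
parametrization of the initial triple. We refer to it as \emph{the}
conservative solution.

\section{Real-valued reflectionless CH solutions\\ and the associated
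isospectral torus}\label{s5}

We now prescribe the spectrum and impose the following condition on it.

\begin{hypothesis}\label{h5.1}
Let $\Sigma\subset\bbR$ be compact with $0\in\Sigma\neq\{0\}$. Suppose that
there are $\kappa\in(0,1]$ and a nondecreasing function
$\delta\colon(0,\infty)\to(0,\infty)$ such that
\begin{gather}
|\Sigma\cap[s-d,s+d]|\ge\kappa d,\quad s\in\Sigma\setminus\{0\},\;
0<d\le\delta(|s|), \label{5.1}\\
\lim_{r\downarrow0}r\ln\delta(r)=0. \label{5.2}
\end{gather}
\end{hypothesis}

With constant $\delta$ this covers the union of $\{0\}$ with any compact
homogeneous set. Another example is
$\{0\}\cup\bigcup_{j\ge1}[2^{-j},2^{-j}(1+\exp(-2^{j/2}))]$, for which $0$ is
an irregular point by Wiener's criterion.

Let $\Iso(\Sigma)$ and $\cX(\Sigma)$ denote the sets of reflectionless
admissible pairs and of reflectionless Jacobi data with spectrum $\Sigma$. We
write
\[
\Sigma=[E^-,E^+]\setminus\cO,\quad \cO=\bigcup_{j\in\Lambda}\cO_j,\quad
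\cO_j=(E_j^-,E_j^+),
\]
where the $\cO_j$ are the bounded gaps, and denote the midpoints of
$[E^-,E^+]$ and $\cO_j$ by $\bar E$ and $\bar E_j$. A \emph{divisor} $\hat\mu$
consists of points $\hat\mu_j=(\mu_j,\sigma_j)\in\overline{\cO_j}\times\{\pm1\}$,
$j\in\Lambda$, where the two signs are identified at the endpoints of
$\cO_j$. The divisors form a product of circles, denoted by $\cD(\Sigma)$. For
$c\in\prod_j\overline{\cO_j}$ we put
$\chi_c=\frac12\one_\Sigma+\sum_j\one_{(c_j,E_j^+)}$ and
\begin{equation}
\begin{split}
F_c(z)&=\frac1{z-E^-}\exp\Big(-\int\frac{\chi_c(s)\,ds}{s-z}\Big)\\
&=\frac1{\sqrt{(z-E^-)(z-E^+)}}\prod_{j\in\Lambda}
\frac{z-c_j}{\sqrt{(z-E_j^-)(z-E_j^+)}}.
\end{split}\label{5.3}
\end{equation}
Both $1/F_c$ and $-F_c$ are Herglotz functions, and the sign of $F_c(s)$ on
$\cO_j$ is that of $c_j-s$. Moreover, $-F_c$ is the Cauchy transform of a
probability measure on $\Sigma$. By \eqref{5.1} and Theorem \ref{t3.1}, this
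measure equals $\pi^{-1}|F_c|\,ds$ on $\Sigma\setminus\{0\}$.

\begin{lemma}\label{l5.2}
Assume Hypothesis \ref{h5.1}. Each $X\in\cX(\Sigma)$ determines a divisor by
the conditions $F=F_\mu$ and, if $\mu_j\in\cO_j$, $\sigma_j=G(\mu_j)$. Every
divisor arises in this way, and two elements of $\cX(\Sigma)$ have the same
divisor if and only if they belong to the same pair $(u,\nu)$. Moreover,
\begin{equation}
2U=\sum_{j\in\Lambda}(\mu_j-\bar E_j)-\bar E. \label{5.4}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{3.6}, $F$ is strictly decreasing on each gap, negative to the left of
$\Sigma$, and positive to its right. It is purely imaginary a.e.\ on $\Sigma$.
The exponential Herglotz representation therefore gives $F=F_\mu$ for a unique
$\mu$, and expansion at $\infty$ gives \eqref{5.4}.

Now fix $\mu$. The Jacobi data with $F=F_\mu$ correspond to the decompositions
$\rho=\rho_++\rho_-$ of the measure $\rho$ of $D=1/F_\mu$. By Theorem
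\ref{t3.1}, $\rho$ consists of the part $\pi^{-1}|F_\mu|^{-1}\one_\Sigma\,ds$,
an atom at each $\mu_j\in\cO_j$, and possibly an atom at $0$. The condition
$\Im B=0$ a.e.\ on $\Sigma$ means that the absolutely continuous part is
divided equally. The functions $F$ and $G$ are always analytic off $\Sigma$.
The function $H=(1-G^2)/F$ is analytic at $\mu_j\in\cO_j$ if and only if
$G(\mu_j)=\pm1$, that is, if and only if the atom at $\mu_j$ belongs entirely
to $\rho_\pm$. If these conditions hold, the spectrum equals $\Sigma$, because
by \eqref{5.1} the measure of $-F_\mu$ charges every neighborhood of each
point of $\Sigma\setminus\{0\}$. Thus a divisor determines everything except
the distribution of the atom at $0$, and Theorem \ref{t4.1}\,$(iii)$ completes
the proof.
\end{proof}

We approximate $\Sigma$ by $\Sigma^N=\Sigma+[-\varepsilon_N,\varepsilon_N]$,
where $0\le\varepsilon_N\to0$, and mark the associated objects by a
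superscript $N$. If $\varepsilon_N>0$, then $\Sigma^N$ is a finite union of
intervals with $0$ in its interior. Each $j\in\Lambda$ labels a gap
$\cO_j^N\subseteq\cO_j$ for large $N$. We write $\hat\mu^N\to\hat\mu$ if, for
every $j$, one has $\mu_j^N\to\mu_j$ and, when $\mu_j\in\cO_j$, also
$\sigma_j^N\to\sigma_j$. If $c^N\to c$ coordinatewise, then
$\chi^N_{c^N}\to\chi_c$ in $L^2(\bbR)$. Since the Hilbert transform is bounded
on $L^2(\bbR)$, this implies
\begin{equation}
\begin{aligned}
&F^N_{c^N}\to F_c&&\text{locally uniformly on }\bbC\setminus\Sigma,\\
&|F^N_{c^N}(\dott+i0)|\to|F_c(\dott+i0)|&&\text{locally in measure on }\bbR.
\end{aligned}\label{5.5}
\end{equation}

\begin{lemma}\label{l5.3}
Assume Hypothesis \ref{h5.1}. If $X^N\in\cX(\Sigma^N)$ and $X^N\to X$, then
$X\in\cX(\Sigma)$, and the divisors of $X^N$ converge to that of $X$.
\end{lemma}

\begin{proof}
The spectrum of $X$ is contained in $\Sigma$, and $G^N\to G$ locally uniformly
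off $\Sigma$. By \eqref{5.5}, every limit point $\mu$ of $\mu^N$ satisfies
$F=F_\mu$, so $\mu^N\to\mu$. Since
$\rho^N_\pm\ge(2\pi)^{-1}|F^N|^{-1}\one_\Sigma\,ds$, Fatou's lemma gives
$\rho_\pm\ge(2\pi)^{-1}|F|^{-1}\one_\Sigma\,ds$. Hence the absolutely
continuous part of $\rho$ is divided equally, and $X\in\cX(\Sigma)$. Finally,
$\sigma_j^N=G^N(\mu_j^N)\to G(\mu_j)$ if $\mu_j\in\cO_j$.
\end{proof}

\begin{corollary}\label{c5.4}
Assume Hypothesis \ref{h5.1}. Then $\Iso(\Sigma)$ is homeomorphic to
$\cD(\Sigma)$.
\end{corollary}

\begin{proof}
By Lemma \ref{l5.3} with $\varepsilon_N=0$, the set $\cX(\Sigma)$ is compact
and maps continuously onto $\cD(\Sigma)$. By Theorem \ref{t4.1} it maps
continuously onto $\Iso(\Sigma)$. Both images are Hausdorff spaces, and the two
maps have the same fibers by Lemma \ref{l5.2}.
\end{proof}

The next lemma is the only place where \eqref{5.2} is used. The weight $s$ in
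it compensates for the thinness of $\Sigma$ near $0$.

\begin{lemma}\label{l5.5}
Assume Hypothesis \ref{h5.1}. If $c^N\to c$ coordinatewise, then
\[
sF^N_{c^N}(s)\one_{\cO^N}(s)\to sF_c(s)\one_{\cO}(s)\quad\text{in }L^1(\bbR).
\]
\end{lemma}

\begin{proof}
Abbreviate $F^N=F^N_{c^N}$, and let $\vartheta^N$ and $\vartheta$ be the
probability measures of $-F^N$ and $-F_c$. Pointwise convergence follows from
\eqref{5.5}, so it suffices to prove uniform integrability. We may assume
$\delta(r)\le r/8$. For $r>0$ put
\[
I_r=\{r\le|s|\le2r\},\quad I_r^*=\{r/2\le|s|\le4r\},\quad
\delta_r=\delta(r/2).
\]
Let $s\in I_r\cap\cO^N$ and $d=d(s)=\dist(s,\Sigma^N)$. The constants $C$ below
depend only on $\kappa$.

First suppose $d\le\delta_r$. The set $S=\Sigma^N\cap[s-3d,s+3d]$ lies in
$I_r^*$ and satisfies $|S|\ge\kappa d$. Indeed, if $\varepsilon_N\ge d$, the
nearest component of $\Sigma^N$ has length at least $2d$. Otherwise one
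applies \eqref{5.1} at a point of $\Sigma$ within distance $2d$ of $s$. Since
$\vartheta^N$ does not charge $(s-d,s+d)$, its Cauchy transform obeys
$|F^N(s)-F^N(s+id)|\le\sqrt2\,|\Im F^N(s+id)|$, and so
$|F^N(s)|\le3|F^N(s+id)|$. The positive harmonic function $\Re(iF^N)^{-1/2}$
lies between $|2F^N|^{-1/2}$ and $|F^N|^{-1/2}$ and dominates the Poisson
integral of its boundary values. Hence
\[
\int_S|F^N|^{-1/2}\le Cd\,|F^N(s+id)|^{-1/2}.
\]
Combining this with $\kappa^2d^2\le\int_S|F^N|^{1/2}\int_S|F^N|^{-1/2}$, we find
\begin{equation}
|F^N(s)|\le C(\mathcal Mf^N)(s)^2,\quad
f^N=|F^N|^{1/2}\one_{\Sigma^N\cap I_r^*}, \label{5.6}
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. As $\mathcal M$
is bounded on $L^2(\bbR)$, the integral of $|F^N|$ over these points $s$ is at
most $C\vartheta^N(I_r^*)$.

Next suppose $d>\delta_r$, and put $p=\vartheta^N(I_r^*)$. The part of
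$\vartheta^N$ outside $I_r^*$ contributes at most $2/r$ to $|F^N(s)|$. The
Cauchy transform of the remaining part is bounded by $p/\delta_r$ at these
points. By the weak type $(1,1)$ inequality, its modulus exceeds $\tau$ on a
set of measure at most $Cp/\tau$. Its integral over these points is therefore
at most
\[
2r\cdot\frac pr+\int_{p/r}^{p/\delta_r}\frac{Cp}\tau\,d\tau
\le Cp\ln(r/\delta_r).
\]
Together the two cases give
\[
\int_{I_r\cap\cO^N}|sF^N(s)|\,ds\le Cr+Cr\ln(r/\delta_r)\,\vartheta^N(I_r^*).
\]
We sum over $r=2^{-l}r_0$, $l\ge1$. The sets $I_r^*$ have bounded overlap and
$\vartheta^N$ has total mass one, so
\begin{equation}
\int_{[-r_0,r_0]\cap\cO^N}|sF^N(s)|\,ds\le
Cr_0+C\sup_{r\le r_0}r\ln(r/\delta_r). \label{5.7}
\end{equation}
By \eqref{5.2} this tends to zero as $r_0\downarrow0$, uniformly in $N$.

It remains to prove uniform integrability on a fixed set $I_r$. Since
$\vartheta^N\to\vartheta$ weakly, one has
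$\int_{\Sigma^N}|sF^N|\to\int_\Sigma|sF_c|$. By \eqref{5.5} and Scheff\'e's
lemma, $|sF^N|\one_{\Sigma^N}$ converges in $L^1(\bbR)$. Thus $f^N$, and with it
$\mathcal Mf^N$, converges in $L^2(\bbR)$. The majorants in \eqref{5.6} are
therefore uniformly integrable. At the remaining points of $I_r\cap\cO^N$ one
has $|F^N|\le1/\delta_r$.
\end{proof}

We also need the Dubrovin equations of \cite{GH}, \cite{EGHKT} in Lagrangian
form. We derive them directly, since no smoothness has been assumed.

\begin{lemma}\label{l5.6}
Let $\Sigma\ni0$ be a union of $n+1$ disjoint nondegenerate compact intervals.
Let $\sR$ be the monic polynomial whose zeros are their $2n+2$ endpoints, with
$\sR^{1/2}\sim z^{n+1}$ at $\infty$. Let $\hat\mu(\xi,t)$ be the divisor of
$X(\xi,t)$ for a conservative solution in $\Iso(\Sigma)$, and put
$Y_j=\sigma_j\sR(\mu_j)^{1/2}$. Then $\mu_j$ and $Y_j$ are locally Lipschitz,
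and a.e.
\begin{equation}
(\dot\mu_j,\dot Y_j)=\frac{(2Y_j,\sR_z(\mu_j))}{\prod_{l\ne j}(\mu_j-\mu_l)},
\qquad \mu_j\,(\mu_j',Y_j')=y'\,(\dot\mu_j,\dot Y_j). \label{5.8}
\end{equation}
\end{lemma}

\begin{proof}
Put $(\sF,\sG,\sH)=\sR^{1/2}(F,G,H)$. Then $\sF=\prod_j(z-\mu_j)$, and the
measure of $D=\sR^{1/2}/\sF$ has no atoms on $\Sigma$. By the proof of Lemma
\ref{l5.2}, $B$ is rational, with simple poles at those $\mu_j$ which lie in
$\cO_j$. Hence $\sG=B\sF$ is a polynomial of degree less than $n$ with
$\sG(\mu_j)=Y_j$, and $\sH=(\sR-\sG^2)/\sF$ is a polynomial as well. The
coefficients are locally Lipschitz in $(\xi,t)$ because the values at large
$z$ are. The same then holds for the simple zeros $\mu_j$ and for $Y_j$. The
three polynomials satisfy \eqref{3.9} and \eqref{4.4}. At $z=\mu_j$ these
equations give $(\dot\sF,\dot\sG)=(-2\sG,\sH)$ and
$\mu_j(\sF',\sG')=y'(-2\sG,\sH)$. Now differentiate $\sF(\mu_j)=0$ and
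$Y_j=\sG(\mu_j)$, and use that $\sR_z=2\sG\sG_z+\sF_z\sH$ at $z=\mu_j$.
\end{proof}

We can now prove the principal result. We write $\bbT=\bbR/\bbZ$.

\begin{theorem}\label{t5.7}
Assume Hypothesis \ref{h5.1}. Then there are a homeomorphism
$\cA\colon\Iso(\Sigma)\to\bbT^\Lambda$ and vectors $\eta,\zeta\in\bbR^\Lambda$
with the following property. For all $(u_0,\nu_0)\in\Iso(\Sigma)$ and
$(x,t)\in\bbR^2$, the conservative solution with these initial data satisfies
\begin{equation}
\cA\big(u(\dott+x,t),\nu(\dott+x,t)\big)=\cA(u_0,\nu_0)+\eta x+\zeta t.
\label{5.9}
\end{equation}
In particular, $u$ is a Bohr almost periodic function of $(x,t)\in\bbR^2$, and
so is $\int\phi(x'-x)\,\nu(dx',t)$ for each compactly supported continuous
function $\phi$.
\end{theorem}

\begin{proof}
We identify $\Iso(\Sigma)$ with $\cD(\Sigma)$ by Corollary \ref{c5.4}, assume
$\Lambda\ne\emptyset$, and choose $\varepsilon_N>0$. Functions on the gaps are
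extended by zero to $\bbR$.

\emph{Construction of $\cA$.} For $k\in\Lambda$ consider
\[
\varphi_{k,c}(s)=\frac{sF_c(s)}{s-c_k},\quad s\in\cO.
\]
This function does not depend on $c_k$ and has no zeros in $\cO_k$. It is the
difference of the functions $sF_c(s)$ for $c_k=E_k^-$ and $c_k=E_k^+$, divided
by $|\cO_k|$. Lemma \ref{l5.5} therefore shows that
\begin{equation}
\varphi^N_{k,c^N}\to\varphi_{k,c}\text{ in }L^1(\bbR)\quad\text{whenever }
c^N\to c. \label{5.10}
\end{equation}
If $\Sigma^N$ has $n$ gaps, then $\varphi^N_{k,c}$ belongs to the
$n$-dimensional space $V^N$ of functions $sp(s)/\sR^N(s)^{1/2}$, where $p$ is a
real polynomial of degree less than $n$. If such a function has integral zero
over a gap, then $p$ vanishes somewhere in that gap. Hence an element of $V^N$
is determined by its $n$ gap integrals, and there is a basis $\omega^N_k$ with
\begin{equation}
2\int_{\cO_j^N}\omega_k^N\,ds=\delta_{j,k}. \label{5.11}
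\end{equation}
Since $\omega_k^N$ has a zero $c_j^{k,N}$ in each gap with $j\ne k$, it has the
form $\omega_k^N=\frac12\eta_k^N\varphi^N_{k,c^{k,N}}$. We pass once and for
all to a subsequence along which $c^{k,N}\to c^k$ for every $k$. By
\eqref{5.10}, $\eta_k^N\to\eta_k=(\int_{\cO_k}\varphi_{k,c^k})^{-1}$, and
$\omega_k^N$ converges in $L^1(\bbR)$ to a function $\omega_k$ which satisfies
\eqref{5.11} on the gaps of $\Sigma$. Define
\begin{equation}
\cA_k(\hat\mu)=\sum_{j\in\Lambda}\sigma_j\int_{E_j^-}^{\mu_j}\omega_k(s)\,ds
\pmod 1, \label{5.12}
\end{equation}
and define $\cA_k^N$ in the same way. The series converges absolutely. By
\eqref{5.11} its value does not depend on the signs attached to gap endpoints.
Since $\omega_k\in L^1(\bbR)$, the map $\cA$ is continuous. Passing to
subsequences along which all $\sigma^N_j$ converge, one also obtains
\begin{equation}
\cA_k^N(\hat\mu^N)\to\cA_k(\hat\mu)\quad\text{whenever }\hat\mu^N\to\hat\mu.
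\label{5.13}
\end{equation}

\emph{Surjectivity.} By \eqref{5.11}, $\cA^N$ is a map between $n$-dimensional
tori which induces an isomorphism of fundamental groups. It has degree $\pm1$
and hence is onto. Given a point of $\bbT^\Lambda$, choose preimages
$\hat\mu^N$ of its projections, extract a convergent subsequence, and apply
\eqref{5.13}.

\emph{Injectivity.} Suppose that $\cA(\hat\mu)=\cA(\hat\tau)$ but
$\hat\mu_i\ne\hat\tau_i$ for some $i$. Choose $\hat\mu^N\to\hat\mu$ and
$\hat\tau^N\to\hat\tau$. On the $j$th circle join $\hat\mu_j^N$ to
$\hat\tau_j^N$ by a path $\gamma_j^N$ which never reverses direction, so that
$\sigma\,ds$ has constant sign along it. Put
\[
\theta_k^N=\sum_j\int_{\gamma_j^N}\omega_k^N\,\sigma\,ds.
\]
An additional full turn on the $j$th circle changes $\theta_k^N$ by
$\pm\delta_{j,k}$. We may thus arrange that $|\theta_k^N|\le1/2$ for all $k$.
Then $\theta_k^N\to0$ for each $k$ by \eqref{5.13}.

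Consider $\varphi^N=\varphi^N_{i,c^N}$, where each $c_j^N$ is an endpoint of
$\cO_j^N$. On $\cO_i^N$ its sign is that of $-s$. On $\cO_j^N$, $j\ne i$, its
sign is that of $s(s-\bar E_i)(c_j^N-s)$. This sign is constant and can be
prescribed by the choice of $c_j^N$ alone. We choose these endpoints so that
the integrals $\int_{\gamma_j^N}\varphi^N\sigma\,ds$ are all nonnegative or all
nonpositive. Along a subsequence $c^N\to c$, and hence
$\varphi^N\to\varphi=\varphi_{i,c}$ in $L^1(\bbR)$. Expanding
$\varphi^N=2\sum_k(\int_{\cO_k}\varphi^N)\,\omega_k^N$, we obtain
\[
\int_{\gamma_i^N}|\varphi^N|\,|ds|
\le\Big|\sum_j\int_{\gamma_j^N}\varphi^N\sigma\,ds\Big|
\le\|\varphi^N-\varphi\|_1+2\sum_k|\theta_k^N|\int_{\cO_k}|\varphi|.
\]
The right-hand side tends to zero by dominated convergence. But
$\hat\mu_i\ne\hat\tau_i$, so along a further subsequence the projections of
$\gamma_i^N$ cover a fixed nondegenerate subinterval of $\cO_i$. Since
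$\varphi$ has no zeros there, this is a contradiction. Thus $\cA$ is a
continuous bijection of compact Hausdorff spaces, and hence a homeomorphism.

\emph{Linearization.} Consider first a solution in $\Iso(\Sigma^N)$. Fix $k$,
drop the index $N$, and put $p(z)=\prod_{j\ne k}(z-c_j^k)$. On the real ovals
of the curve $Y^2=\sR(z)$ over the gaps, $\omega_k\,\sigma\,ds$ is the smooth
differential $\eta_kzp(z)\,dz/(2Y)$. The form $dz/(2Y)=dY/\sR_z$ takes the
value one on the vector $(2Y,\sR_z)$. No $\mu_j$ vanishes, since $0$ is
interior to $\Sigma^N$. Lemma \ref{l5.6} and the partial fraction expansion of
$p/\sF$ therefore give
\begin{align*}
\partial_\xi\cA_k(\hat\mu)&=\eta_ky'\sum_j\frac{p(\mu_j)}{\sF_z(\mu_j)}
=\eta_ky',\\
\partial_t\cA_k(\hat\mu)&=\eta_k\sum_j\frac{\mu_jp(\mu_j)}{\sF_z(\mu_j)}
=\eta_k\Big(\sum_j\mu_j-\sum_{j\ne k}c_j^k\Big)=\eta_k\dot y+\zeta_k.
\end{align*}
In the last step we used $\dot y=2U$ and \eqref{5.4}, and set
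\begin{equation}
\zeta_k=\eta_k\Big(\bar E+\bar E_k+\sum_{j\ne k}(\bar E_j-c_j^k)\Big).
\label{5.14}
\end{equation}
Restoring the index $N$ and integrating, we arrive at
\begin{equation}
\cA_k^N(\hat\mu^N(\xi,t))=\cA_k^N(\hat\mu^N(0,0))+\eta_k^Ny^N(\xi,t)+\zeta_k^Nt.
\label{5.15}
\end{equation}
Since $\sum_j|\cO_j|<\infty$, the numbers $\zeta_k^N$ converge to the number
$\zeta_k$ which \eqref{5.14} defines for $\Sigma$.

Now let $(u_0,\nu_0)\in\Iso(\Sigma)$ have the divisor $\hat\mu$. Choose
$X^N\in\cX(\Sigma^N)$ whose divisors converge to $\hat\mu$. A subsequence of
$X^N$ converges. By Lemmas \ref{l5.2} and \ref{l5.3}, its limit is $X(0)$ for a
normalized triple representing $(u_0,\nu_0)$. Theorem \ref{t4.1}\,$(ii)$ and
the continuity of the Toda flow on $\cX_R$ give $X^N(\xi,t)\to X(\xi,t)$ and
$y^N(\xi,t)\to y(\xi,t)$. By Lemma \ref{l5.3} and \eqref{5.13}, identity
\eqref{5.15} passes to the limit. This proves \eqref{5.9}, because $X(\xi,t)$
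belongs to the pair at time $t$ translated by $x=y(\xi,t)$, and $y(\dott,t)$ is
onto.

Finally, $u(0)$ and $\int\phi\,d\nu$ are continuous functions on
$\Iso(\Sigma)$, and hence on the compact group $\bbT^\Lambda$. Their
restrictions to the orbits \eqref{5.9} are therefore almost periodic.
\end{proof}

Hypothesis \ref{h5.1} is weak enough to hold for all periodic data. The Floquet
theory in the following proof is essentially that of \cite{EKN}; we include it
in our notation.

\begin{corollary}\label{c5.8}
Let $(u_0,\nu_0)\ne(0,0)$ be an admissible pair of period $\Omega>0$. Then its
spectrum $\Sigma$ satisfies Hypothesis \ref{h5.1}, and the $\Omega$-periodic
admissible pairs with spectrum $\Sigma$ form the torus
$\Iso(\Sigma)\cong\bbT^\Lambda$. The conservative solution $u(x,t)$ is almost
periodic in $t$, uniformly in $x$. This applies in particular to the
conservative solution of \eqref{1.1} with any real-valued periodic initial
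value $u_0\in H^1_{\rm loc}(\bbR)$.
\end{corollary}

\begin{proof}
A normalized triple satisfies $y(\xi+\ell)=y(\xi)+\Omega$ with
$\ell=\Omega+\nu_0([0,\Omega))$, and $U$, $h$, $n_\pm$ have period $\ell$. Let
$T(\lambda)$ be the transfer matrix of \eqref{3.1}, \eqref{4.1} from $0$ to
$\ell$, multiplied on the left by $\operatorname{diag}(e^{-\Omega},e^\Omega)$.
Put $\Delta=\frac12\operatorname{tr}T$, so that $\Delta(0)=\cosh\Omega>1$.

By \eqref{4.3}, $\tilde n=n_+-D$ is a second periodic solution of the Riccati
equation for $n_+$. Hence, at $\xi=0$ and for $\lambda\in\bbC_+$, the vectors
$(1,n_+)^\top$ and $(1,\tilde n)^\top$ are eigenvectors of $T$, with eigenvalues
$\varrho$ and $1/\varrho$, say. One has $\rho_+\ne0$. Indeed, otherwise
$(e^{-2y}A_+)'=-K_{11}$ would force $K_{11}=K_{12}=0$ on $(0,\infty)$, and
periodicity would give $U=h=0$. By \eqref{4.8}, the left-hand side of
\eqref{3.2} equals $|\varrho|^{2l}\Im n_+$ at $\xi=l\ell$. It tends to zero as
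$l\to\infty$, so $|\varrho|<1$. Consequently, the set
$\mathcal E=\Delta^{-1}([-1,1])$ is real.

The numbers $n_+$ and $\tilde n$ are the roots of
$T_{12}n^2+(T_{11}-T_{22})n-T_{21}$, and
\begin{gather*}
\varrho-\varrho^{-1}=T_{12}D,\quad B=z+2U+n_++\tilde n,\\
D^2-B^2=-(z+2U+2n_+)(z+2U+2\tilde n).
\end{gather*}
Thus $(\varrho-\varrho^{-1})(F,G,H)$ extends analytically to $z\ne0$ and is real
for real $z$. Since $(\varrho-\varrho^{-1})^2=4(\Delta^2-1)$, the functions
$F,G,H$ are analytic off the compact set $\Sigma=\{0\}\cup(-1/\mathcal E)$ and
purely imaginary a.e.\ on it. As $J\ne0$, the set $\mathcal E$ is not empty and
$\Delta$ is not constant.

Because $\mathcal E$ is real, $d\Delta/d\lambda\ne0$ wherever
$\Delta\in(-1,1)$. By the open mapping theorem, such points are dense in
$\mathcal E$. So each $\lambda\in\mathcal E$ lies in a closed subinterval of
$\mathcal E$ which is unbounded or is mapped onto $[-1,1]$. The part of this
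interval in $[\lambda-1,\lambda+1]$ has length at least
\[
\min\Big\{1,\;2\big/\max_{[\lambda-1,\lambda+1]}|d\Delta/d\lambda|\Big\}.
\]
By \eqref{3.4} and Cauchy's estimate this is at least $e^{-o(|\lambda|)}$. The
map $\lambda\mapsto-1/\lambda$ shortens this interval by a factor of at most
$(|\lambda|+1)^2$. Hence $\Sigma$ satisfies Hypothesis \ref{h5.1} with
$\kappa=1$. As in Lemma \ref{l5.2}, the spectrum is all of $\Sigma$, and so
$(u_0,\nu_0)\in\Iso(\Sigma)$.

By \eqref{5.9}, $\eta\Omega=0$ in $\bbT^\Lambda$, so every element of
$\Iso(\Sigma)$ has period $\Omega$. Conversely, we have just seen that periodic
pairs are reflectionless. The remaining claims follow from Theorem \ref{t5.7}.
\end{proof}

\begin{remark}\label{r5.9}
Let $\Sigma$ be as in Lemma \ref{l5.6}. Wherever no $\mu_j$ vanishes,
\eqref{5.8} and \eqref{5.4} are the Dubrovin equations in $x=y$ and the trace
formula of \cite{GH}, \cite{EGHKT}. Evaluating \eqref{4.4} for $\sF,\sG,\sH$ at
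$z=0$ shows that there $w=-\sR(0)\prod_j\mu_j^{-2}\,dx$.\\
$(i)$ If $0$ is an outer endpoint of $\Sigma$, then $\Iso(\Sigma)$ is thus the
torus of smooth solutions of the $n$th stationary CH equation in
\cite[Corollary 5.9]{GH}. If $0$ is interior to a band, it is the torus of
\cite{EGHKT}.\\
$(ii)$ If $0$ is an endpoint of the gap $\cO_{j}$, then the manifold
$\bbT^{n-1}\times\bbR$ of cusped solutions in \cite[Theorem 5.11]{GH} is the
open dense subset $\{\mu_j\ne0\}$ of $\Iso(\Sigma)$. Adding the solutions with
a cusp at the base point gives the compact torus $\bbT^n$, on which both flows
are global and linear.
\end{remark}

\begin{remark}
We do not know whether \eqref{5.2} is necessary for Theorem \ref{t5.7}. We have
not considered the higher flows of the CH hierarchy, nor the uniqueness of weak
solutions of \eqref{2.1} for general admissible data.
\end{remark}

\begin{thebibliography}{99}
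\bibitem{AF01} M.~S.~Alber and Yu.~N.~Fedorov, \emph{Algebraic geometrical
solutions for certain evolution equations and Hamiltonian flows on nonlinear
subvarieties of generalized Jacobians}, Inverse Problems \textbf{17} (2001),
1017--1042.
\bibitem{BSS01} R.~Beals, D.~H.~Sattinger, and J.~Szmigielski, \emph{Peakons,
strings, and the finite Toda lattice}, Comm.\ Pure Appl.\ Math.\ \textbf{54}
(2001), 91--106.
\bibitem{BLY} R.~Bessonov, M.~Luki\'c, and P.~Yuditskii, \emph{Reflectionless
canonical systems, II. Almost periodicity and character-automorphic Fourier
transforms}, arXiv:2011.05266.
\bibitem{dB68} L.~de Branges, \emph{Hilbert Spaces of Entire Functions},
Prentice-Hall, 1968.
\bibitem{BC07} A.~Bressan and A.~Constantin, \emph{Global conservative
solutions of the Camassa--Holm equation}, Arch.\ Ration.\ Mech.\ Anal.\
\textbf{183} (2007), 215--239.
\bibitem{CH93} R.~Camassa and D.~D.~Holm, \emph{An integrable shallow water
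equation with peaked solitons}, Phys.\ Rev.\ Lett.\ \textbf{71} (1993),
1661--1664.
\bibitem{CEK} X.-K.~Chang, J.~Eckhardt, and A.~Kostenko, \emph{Infinite-peakon
solutions of the Camassa--Holm equation}, arXiv:2509.23826.
\bibitem{CM99} A.~Constantin and H.~P.~McKean, \emph{A shallow water equation
on the circle}, Comm.\ Pure Appl.\ Math.\ \textbf{52} (1999), 949--982.
\bibitem{Cr89} W.~Craig, \emph{The trace formula for Schr\"odinger operators on
the line}, Comm.\ Math.\ Phys.\ \textbf{126} (1989), 379--407.
\bibitem{EGHKT} J.~Eckhardt, F.~Gesztesy, H.~Holden, A.~Kostenko, and
G.~Teschl, \emph{Real-valued algebro-geometric solutions of the two-component
Camassa--Holm hierarchy}, Ann.\ Inst.\ Fourier \textbf{67} (2017), 1185--1230.
\bibitem{EK14} J.~Eckhardt and A.~Kostenko, \emph{An isospectral problem for
global conservative multi-peakon solutions of the Camassa--Holm equation},
Comm.\ Math.\ Phys.\ \textbf{329} (2014), 893--918.
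\bibitem{EK20} J.~Eckhardt and A.~Kostenko, \emph{The inverse spectral problem
for periodic conservative multi-peakon solutions of the Camassa--Holm
equation}, arXiv:1801.04612.
\bibitem{EK23} J.~Eckhardt and A.~Kostenko, \emph{The conservative
Camassa--Holm flow with step-like irregular initial data}, arXiv:2310.06658.
\bibitem{EKN} J.~Eckhardt, A.~Kostenko, and N.~Nicolussi, \emph{Trace formulas
and continuous dependence of spectra for the periodic conservative
Camassa--Holm flow}, J.\ Differential Equations \textbf{268} (2020),
3016--3034.
\bibitem{GH} F.~Gesztesy and H.~Holden, \emph{Real-valued algebro-geometric
solutions of the Camassa--Holm hierarchy}, Philos.\ Trans.\ Roy.\ Soc.\ A
\textbf{366} (2008), 1025--1054. Statement numbers refer to the arXiv version
of August 2002.
\bibitem{GHR13} K.~Grunert, H.~Holden, and X.~Raynaud, \emph{Periodic
conservative solutions for the two-component Camassa--Holm system},
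arXiv:1301.1558.
\bibitem{HR08} H.~Holden and X.~Raynaud, \emph{Periodic conservative solutions
of the Camassa--Holm equation}, Ann.\ Inst.\ Fourier \textbf{58} (2008),
945--988.
\bibitem{JZ14} R.~Johnson and L.~Zampogni, \emph{The Sturm--Liouville hierarchy
of evolution equations and limits of algebro-geometric initial data}, SIGMA
\textbf{10} (2014), 020.
\bibitem{KK} C.~Kalla and C.~Klein, \emph{New construction of algebro-geometric
solutions to the Camassa--Holm equation and their numerical evaluation},
arXiv:1109.5301.
\bibitem{Le96} B.~Ya.~Levin, \emph{Lectures on Entire Functions}, Amer.\ Math.\
Soc., 1996.
\bibitem{Li} L.-C.~Li, \emph{Long time behaviour for a class of low-regularity
solutions of the Camassa--Holm equation}, arXiv:0712.3229.
\bibitem{MT76} H.~P.~McKean and E.~Trubowitz, \emph{Hill's operator and
hyperelliptic function theory in the presence of infinitely many branch
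points}, Comm.\ Pure Appl.\ Math.\ \textbf{29} (1976), 143--226.
\bibitem{PR09} A.~Poltoratski and C.~Remling, \emph{Reflectionless Herglotz
functions and generalized Lyapunov exponents}, arXiv:0805.4439.
\bibitem{Re18} C.~Remling, \emph{Spectral Theory of Canonical Systems},
De Gruyter, 2018.
\bibitem{SY95} M.~Sodin and P.~Yuditskii, \emph{Almost periodic
Sturm--Liouville operators with Cantor homogeneous spectrum}, Comment.\ Math.\
Helv.\ \textbf{70} (1995), 639--658.
\bibitem{SY97} M.~Sodin and P.~Yuditskii, \emph{Almost periodic Jacobi matrices
with homogeneous spectrum, infinite-dimensional Jacobi inversion, and Hardy
spaces of character-automorphic functions}, J.\ Geom.\ Anal.\ \textbf{7}
(1997), 387--435.
\bibitem{Te00} G.~Teschl, \emph{Jacobi Operators and Completely Integrable
Nonlinear Lattices}, Amer.\ Math.\ Soc., 2000.
\bibitem{VY14} A.~Volberg and P.~Yuditskii, \emph{Kotani--Last problem and
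Hardy spaces on surfaces of Widom type}, Invent.\ Math.\ \textbf{197} (2014),
683--740.
\end{thebibliography}
\end{document}
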